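# Ergodicity and anomalous dissipation for the inviscid Euler and quasi-geostrophic equations with Kraichnan noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 2D Euler and surface quasi-geostrophic equations on $\mathbb T^2$ without friction, driven by an additive noise and by a Kraichnan transport noise of regularity $\alpha$. We allow $\alpha\in(0,1)$ for the first equation and $\alpha\in(0,\frac12)$ for the second. The transport noise may be arbitrarily weak, provided its correlation length is small compared with the torus. The additive noise acts on all modes and may be smooth. We prove that there is exactly one invariant measure, and that it attracts all solutions exponentially fast in total variation, uniformly in the viscosity $\nu\in[0,1]$. As $\nu\to0$, the invariant measures remain bounded in every $L^q$, $q<\infty$, and converge to the inviscid one, while the mean dissipation rate stays constant. We also obtain matching upper and lower bounds for the cumulative spectrum over the whole inertial range.

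## 1. Introduction

On the torus $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$ we study the equation

$$
d\theta+u\cdot\nabla\theta\,dt+\circ\, dW\cdot\nabla\theta=\nu\Delta\theta\,dt+G\,dB,\qquad \theta(0)=x, \tag{1.1}
$$

where $\theta$ is a scalar with mean zero, $\nu\in[0,1]$, and

$$
u=u_\theta=\nabla^\perp\Lambda^{-2s}\theta,\qquad \Lambda=(-\Delta)^{1/2},\qquad s\in\{1,\tfrac12\}. \tag{1.2}
$$

For $s=1$ this is the vorticity form of the Navier–Stokes equation, or of the Euler equation if $\nu=0$. For $s=\frac12$ it is the surface quasi-geostrophic (SQG) equation. The field $W$ is the random velocity of Kraichnan [Kr68]. It is Gaussian, divergence free, white in time and of Hölder regularity $\alpha$ in space. The term $G\,dB$ is an independent random force.

The statistical theory of turbulence concerns the limit $\nu\to0$ with a fixed force. Do the invariant measures stay bounded in this limit? Do they converge to a stationary state of the inviscid equation? Is that state unique and attracting, and what is its spectrum? We answer these questions for (1.1).

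Without transport noise, unique ergodicity is known for various positive dissipations [HM06, CGV14, RZZ15], with constants that depend on the dissipation. For the Euler equation with friction, invariant measures were constructed in [BF20], and mixing under bounded noise is proved in [BFZ26]. Without friction, inviscid invariant measures have been obtained by scaling the force by $\sqrt\nu$ [Ku04, FS20], so that the dissipation rate tends to zero. Anomalous dissipation is excluded in the deterministic settings of [CR07, CTV14]. The flux laws of [BCPW20] are conditional on assumptions about the limit $\nu\to0$.

With Kraichnan noise and $u=0$, equation (1.1) is the linear passive scalar model [FGV01]. Its anomalous dissipation, anomalous regularization and spectrum have been analysed rigorously in [Ro24, GGM24, DGP25, Ro25]. For the nonlinear equation, Coghi and Maurelli [CM23] discovered that the noise makes the energy balance coercive, and used this to prove well-posedness for the Euler equation on $\mathbb R^2$. Generalized SQG equations were treated in [BGM24, BG]. These nonlinear results concern bounded time intervals. To our knowledge, neither existence nor uniqueness of an invariant measure was known for the forced nonlinear equation with $\nu=0$ and no friction.

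*Main results on ergodicity.* Let $0<\alpha<s$. For every $\nu\in[0,1]$ there is a unique invariant measure $\mu_\nu$, and the transition probabilities converge to it exponentially fast in total variation, with constants independent of $\nu$ (Theorem 4.4). This uses the well-posedness of (1.1) in $L^p$ (Theorem 3.4). The latter is a periodic counterpart of the results quoted above. It includes the SQG equation, which was left aside in [BGM24], but we claim no priority for it.

*Main results on the inviscid limit.* All $L^q$ norms, $q<\infty$, have exponential tails under $\mu_\nu$ uniformly in $\nu$, although the mean viscous dissipation is a positive constant (Theorem 5.1). Moreover,

$$
\sum_{|k|\le N}|k|^2\int|\hat\theta(k)|^2\,d\mu_\nu\asymp N^{2\alpha}\qquad\text{for } 1\ll N\ll\nu^{-1/(2\alpha)}
$$

(Theorem 5.2). Finally $\mu_\nu\to\mu_0$, and the Sobolev regularity of $\mu_0$ has the exact threshold $1-\alpha$ (Theorem 5.3).

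Our method comes from the work of Röckner, Zhu and Zhu [RZZ15] on the subcritical SQG equation. They compare two solutions in the norm of the Hamiltonian. In this norm a cancellation due to Resnick [Re95] leaves only the $L^p$ norm of *one* of the two solutions. Following Odasso [O08], they then steer one solution towards the other by a feedback on low modes, and remove the feedback by Girsanov's theorem. Their argument needs $L^p$ bounds that are uniform in time, which come from the dissipation. Here there is no dissipation, and the direct $L^p$ estimate grows like $\sqrt t$.

We therefore exploit the one-sided form of the estimate. Every solution is steered towards the same reference solution, the one started at $0$. The gain and the number of controlled modes tend to infinity in finite time, as in the couplings of Wang [W11] and the control strategy of Lebeau and Robbiano [LR95]. The cost of the steering then depends only on the Hamiltonian of the initial datum, and the Hamiltonian is a Lyapunov function. The uniform $L^q$ bounds are obtained afterwards, as a consequence of mixing.

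Section 2 contains the hypotheses and the basic estimates. Solutions are constructed in Section 3. Section 4 proves ergodicity, and Section 5 treats the inviscid limit. Appendix A proves the lattice estimate that describes the effect of the transport noise.

## 2. Notations and preliminaries

We use the normalized Lebesgue measure on $\mathbb T^2$. The spaces $L^q$ and $H^r$ consist of functions with mean zero, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$, and $\|f\|_{H^r}=|\Lambda^rf|$. Let $\mathbb Z^2_0=\mathbb Z^2\setminus\{0\}$. For each pair $\pm k\in\mathbb Z_0^2$, let $e_k,e_{-k}$ be the functions $\sqrt2\sin(k\cdot\xi)$ and $\sqrt2\cos(k\cdot\xi)$. We write $P_N$ for the projection onto the modes $|k|\le N$, and $k\wedge j=k\cdot j^\perp$. For probability measures, $\|\mu-\mu'\|_{\rm var}=\sup_A|\mu(A)-\mu'(A)|$.

Let $W_j,B_j$, $j\in\mathbb Z^2_0$, be independent Brownian motions on a stochastic basis satisfying the usual conditions, and let $B=\sum B_je_j$.

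**Hypothesis K.** $W=\sum_j\sigma_jW_j$, where

$$
\sigma_j=\sqrt{a(j)}\,j^\perp e_j,\qquad a(j)=\kappa\,(J^2+|j|^2)^{-2-\alpha}.
$$

Here $0<\alpha<s$, $\kappa>0$ and $J\ge J_0$, where $J_0=J_0(\alpha)\ge1$ is the constant in Lemma 2.3.

**Hypothesis E.** $Ge_k=q_ke_k$, with $\mathcal E:=\sum q_k^2<\infty$ and $|q_k|\ge c\,e^{-|k|^b}$ for some $c>0$ and $0<b<2-2\alpha$.

Thus $1/J$ is the correlation length of $W$. Both hypotheses are assumed throughout. We also fix $p\ge4$ with

$$
1/p<s-\alpha. \tag{2.1}
$$

Constants $c,C$ may depend on $s,\alpha,\kappa,J,p,G$. They do not depend on $\nu$ unless this is stated.

We have $\sum_j\sigma_j\otimes\sigma_j=2\kappa_0I$ with $\kappa_0=\frac14\sum a(j)|j|^2<\infty$. Hence the Itô form of (1.1), which we take as its meaning, is

$$
d\theta=\big[(\nu+\kappa_0)\Delta\theta-\operatorname{div}(u_\theta\theta)\big]dt-\sum_j\operatorname{div}(\sigma_j\theta)\,dW_j+G\,dB. \tag{2.2}
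$$

The first lemma is the one-sided estimate. For $s=\frac12$ it is the computation in the proof of [RZZ15, Theorem 4.2].

**Lemma 2.1.** *Let $\theta,\tilde\theta\in L^p$, $\|\theta\|_{L^p}\le R$ and $\rho=\tilde\theta-\theta\in H^{1-s-\alpha}$. For every $\varepsilon>0$,*

$$
\big|\langle u_{\tilde\theta}\tilde\theta-u_\theta\theta,\nabla\Lambda^{-2s}\rho\rangle\big|\le\varepsilon\|\rho\|^2_{H^{1-s-\alpha}}+C(\varepsilon,R)\|\rho\|_{H^{-s}}^2 .
$$

*The left-hand side vanishes if $\theta=0$.*

*Proof.* Put $\psi=\Lambda^{-2s}\rho$. We have $u_{\tilde\theta}\tilde\theta-u_\theta\theta=u_\rho\tilde\theta+u_\theta\rho$, and $u_\rho\cdot\nabla\psi=0$ pointwise. So only $\langle u_\theta\rho,\nabla\psi\rangle$ remains. If $s=1$, integration by parts gives

$$
\langle u_\theta\rho,\nabla\psi\rangle=\int\partial_i(u_\theta)_l\,\partial_i\psi\,\partial_l\psi. \tag{2.3}
$$

We apply Hölder's inequality, the boundedness of the Riesz transforms and the embedding $H^{1/p}\subset L^{2p/(p-1)}$. We do this in (2.3) if $s=1$, and directly if $s=\frac12$. In both cases

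$$
|\langle u_\theta\rho,\nabla\psi\rangle|\le C\|\theta\|_{L^p}\|\rho\|^2_{H^{1-2s+1/p}} .
$$

By (2.1), $-s<1-2s+1/p<1-s-\alpha$. Interpolation and Young's inequality finish the proof. ∎

For a bounded, positive, even Fourier multiplier $m$ on $\mathbb Z^2_0$, set

$$
F_m(k)=\sum_{j\ne-k}a(j)\,(k\wedge j)^2\,\big(m(k+j)-m(k)\big).
$$

**Lemma 2.2.** *Let $\epsilon\in\{0,1\}$, and let $f$ be an adapted process with*

$$
df=[(\nu+\kappa_0)\Delta f+g]\,dt-\sum_j\operatorname{div}(\sigma_jf)\,dW_j+\epsilon G\,dB,\qquad f(0)\in L^2 .
$$

*Assume that one of the following holds almost surely:*

(a) *$m(k)\le C|k|^{-2}$, $f\in L^2(0,T;L^2)$ and $g\in L^2(0,T;H^{-2})$;*

(b) *$f\in L^2(0,T;H^1)$ and $g\in L^2(0,T;H^{-1})$.*

*Then, with a continuous local martingale $M$,*

$$
d\langle f,mf\rangle=\Big[\sum_k\big(F_m(k)-2\nu|k|^2m(k)\big)|\hat f(k)|^2+2\langle g,mf\rangle+\epsilon\sum_kq_k^2m(k)\Big]dt+dM .
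$$

*In case* (a), *$d\langle M\rangle\le C_m(1+|f|^4)\,dt$.*

*Proof.* Apply Itô's formula for the square of the norm [PR07, Theorem 4.2.5] to $m^{1/2}f$ in the triple $H^1\subset L^2\subset H^{-1}$, after localization. We have

$$
\sum_j|m^{1/2}\operatorname{div}(\sigma_jf)|^2=\sum_k|\hat f(k)|^2\sum_{j\neq-k}a(j)(k\wedge j)^2m(k+j),
$$

and $2\kappa_0|k|^2=\sum_ja(j)(k\wedge j)^2$. These give the formula. In case (a) the displayed sum is at most $C_m|f|^2$, which gives the bound on $\langle M\rangle$. ∎

For $z\ge0$ let $m_z(k)=(z^2+|k|^2)^{-1}$. The next lemma is proved in Appendix A.

**Lemma 2.3.** *There is $J_0(\alpha)\ge1$ such that, if $J\ge J_0$, then for all $z\ge0$ and $k\in\mathbb Z^2_0$,*

$$
c\,|k|^2(z+|k|)^{-2-2\alpha}\le-F_{m_z}(k)\le C\,|k|^2(z+|k|)^{-2-2\alpha}. \tag{2.4}
$$

For $0<r<1$ we have $|k|^{-2r}=c_r\int_0^\infty z^{1-2r}m_z(k)\,dz$. Integrating (2.4) in $z$, or taking $z=0$ when $r=1$, we obtain

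$$
F_{|\cdot|^{-2r}}(k)\le-c(r)\,|k|^{2-2r-2\alpha},\qquad 0<r\le1. \tag{2.5}
$$

On $\mathbb R^2$, estimates of the form (2.5), up to lower order terms, are due to [CM23, GGM24]. The condition $J\ge J_0$ ensures that no lower order term appears here.

## 3. Existence and uniqueness of solutions

**Definition 3.1.** Let $x\in L^p$. A *solution* of (1.1) is an adapted process with paths in $C([0,\infty);H^{-1})\cap L^\infty_{\rm loc}([0,\infty);L^p)$ which starts at $x$ and satisfies (2.2) when tested against each $e_k$.

We first treat $\nu>0$. For later use we allow on the right-hand side of (2.2) an additional drift

$$
-\lambda(t)P_{N(t)}\big(\theta-y(t)\big). \tag{3.1}
$$

Here $\lambda,N\ge0$ are deterministic and continuous on $[0,T]$, and $y$ is progressively measurable with $E\sup_{t\le T}|y(t)|^p<\infty$.

**Proposition 3.2.** *Let $\nu>0$ and $x\in L^p$. Equation (2.2) with the drift (3.1) has a solution on $[0,T]$ with paths in $C([0,T];L^2)\cap L^2(0,T;H^1)$. If $\lambda=0$, this solution satisfies*

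$$
E|\theta(t)|^2+2\nu E\int_0^t|\nabla\theta|^2\,dt'=|x|^2+\mathcal Et, \tag{3.2}
$$

$$
E\sup_{t\le T}\|\theta(t)\|_{L^p}^p\le C_T\big(1+\|x\|^p_{L^p}\big), \tag{3.3}
$$

$$
\big(E\|\theta(t)\|_{L^q}^q\big)^{2/q}\le\|x\|_{L^q}^2+2q\mathcal Et,\qquad 2\le q<\infty. \tag{3.4}
$$

*Proof.* *Step 1: a truncated equation.* As in [CRK06], replace $u_\theta\theta$ by $\Gamma_R(\theta)=\min(1,R/\|\theta\|_{L^4})\,u_\theta\theta$. Then

$$
|\Gamma_R(f)-\Gamma_R(f')|\le CR\|f-f'\|_{L^4},\qquad \langle\Gamma_R(f),\nabla f\rangle=0 .
$$

Also $\sum_j|\sigma_j\cdot\nabla f|^2=2\kappa_0|\nabla f|^2$ and $\|f\|_{L^4}^2\le C|f||\nabla f|$. Since $\nu>0$, the truncated equation is hemicontinuous, weakly monotone, coercive and of linear growth in the triple $H^1\subset L^2\subset H^{-1}$. By [PR07, Theorem 4.2.4] it has a unique solution $\theta^R$.

*Step 2: bounds independent of $R$.* Let $\phi=\phi_n$ satisfy $\phi(0)=\phi'(0)=0$ and $\phi''(v)=q(q-1)(|v|\wedge n)^{q-2}$. Then $\phi_n\uparrow|\cdot|^q$, and

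$$
|\phi'|\le q\phi^{1-1/q},\qquad \phi''\le q(q-1)\phi^{1-2/q}.
$$

Apply Itô's formula to $\int\phi(\theta^R)$, as in [Kr10]. The transport terms vanish because $u$ and $\sigma_j$ are divergence free. The Itô correction of the transport noise cancels the contribution of $\kappa_0\Delta$. Since $\sum q_k^2e_k^2\le2\mathcal E$, we are left with

$$
d\!\int\!\phi(\theta^R)\le\Big[\mathcal E\!\int\!\phi''(\theta^R)-\lambda\langle\phi'(\theta^R),P_N(\theta^R-y)\rangle\Big]dt+\langle\phi'(\theta^R),G\,dB\rangle .
$$

If $\lambda=0$, then $Y=E\int\phi(\theta^R)$ satisfies $Y'\le q(q-1)\mathcal EY^{1-2/q}$, which gives (3.4) for $\theta^R$. The Burkholder–Davis–Gundy inequality gives (3.3).

If $\lambda\neq0$, the case $q=2$ first gives a bound on $E\sup_t|\theta^R|^p$. Since $\|P_Nf\|_{L^\infty}\le C_N|f|$, the case $q=p$ then bounds $E\sup_t\|\theta^R\|^p_{L^p}$. Neither bound depends on $R$.

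*Step 3: removal of the truncation.* For $R'>R$, the processes $\theta^R$ and $\theta^{R'}$ agree until their $L^4$ norm exceeds $R$. As $p\ge4$, the probability that this happens before $T$ tends to $0$ as $R\to\infty$. This defines $\theta$, and (3.3), (3.4) follow from Fatou's lemma. Identity (3.2) is Itô's formula for $|\theta|^2$. ∎

In the rest of this section, put $r=1$ if $s=1$, and $r=1-\alpha$ if $s=\frac12$. In both cases $r\geq\frac12$ and $L^2\subset H^{1-r-\alpha}$.

**Lemma 3.3.** *Let $\theta,\theta'$ be solutions up to a stopping time $\tau\le T$, with viscosities $0\le\nu\le\nu'\le1$ and initial values $x,x'$. If $\nu'>\nu$, let $\theta'$ be the solution of Proposition 3.2. Suppose that the $L^p$ norms of $x$, $x'$, and of both solutions on $[0,\tau)$, are at most $R$. Then $\rho=\theta'-\theta$ satisfies*

$$
\sup_{t\le T}E\|\rho(t\wedge\tau)\|^2_{H^{-r}}+E\int_0^\tau\|\rho\|^2_{H^{1-r-\alpha}}\,dt\le C_{R,T}\Big(\|x'-x\|^2_{H^{-r}}+\sqrt{\nu'-\nu}\Big).
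$$

*Proof.* We use Lemma 2.2(a) with $\epsilon=0$ and

$$
g=-\operatorname{div}(u_{\theta'}\theta'-u_\theta\theta)+(\nu'-\nu)\Delta\theta' .
$$

The multipliers below satisfy $m\le|k|^{-2r}\le|k|^{-1}$. So by (3.2) the last term of $g$ contributes at most

$$
CR\,(\nu'-\nu)\,E\int_0^T|\nabla\theta'|\,dt\le C_{R,T}\sqrt{\nu'-\nu}.
$$

If $s=1$, take $m=|k|^{-2}$. The claim follows from (2.5), Lemma 2.1 and Gronwall's lemma.

If $s=\frac12$, take $m^{(n)}=c_r\int_0^nz^{1-2r}m_z\,dz$. By Hölder's inequality and the embedding $H^{2/p}\subset L^{2p/(p-2)}$,

$$
|\langle u_\rho\theta'+u_\theta\rho,\nabla m^{(n)}\rho\rangle|\le CR\,|\rho|\,\|\rho\|_{H^{1-2r+2/p}}\le\varepsilon|\rho|^2+C_{\varepsilon,R}\|\rho\|^2_{H^{-r}},
$$

uniformly in $n$. Here we used $-r<1-2r+2/p<0$, which follows from (2.1). Take expectations and let $n\to\infty$. Then $m^{(n)}$ increases to $|k|^{-2r}$. By (2.4) and (2.5), $-F_{m^{(n)}}$ is nonnegative and increases to a limit bounded below by $c>0$. Monotone convergence and Gronwall's lemma give the claim. ∎

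**Theorem 3.4.** *For each $\nu\in[0,1]$ and $x\in L^p$, equation (1.1) has a pathwise unique solution $\theta^\nu(\cdot,x)$. It satisfies (3.3) and (3.4), and these solutions form a Markov process on $L^p$. As $\nu\to0$, $\theta^\nu\to\theta^0$ in $C([0,T];H^{-1})$ in probability.*

*Proof.* Lemma 3.3 with $\nu'=\nu$ gives uniqueness, also up to any stopping time.

By Lemma 3.3 and (3.3), $\theta^\nu$ is Cauchy in $L^2(\Omega\times(0,T);H^{1-r-\alpha})$ as $\nu\to0$. The quadratic form $f\mapsto\langle u_ff,\nabla e_k\rangle$ is bounded on $H^{1-r-\alpha}$. For $s=\frac12$ this space is $L^2$, and for $s=1$ we integrate by parts as in (2.3). Moreover,

$$
\sum_j\langle f,\sigma_j\cdot\nabla e_k\rangle^2\le C_k\|f\|_{H^{-1}}^2 .
$$

Hence every term of (2.2), tested against $e_k$, converges in probability uniformly on $[0,T]$. Together with (3.3), this gives convergence in $C([0,T];H^{-1})$ to a solution with $\nu=0$. The bounds (3.3) and (3.4) persist by lower semicontinuity.

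By the Yamada–Watanabe theorem [RSZ08], the law of the solution does not depend on the stochastic basis. It depends measurably on $x$ by Lemma 3.3. The Markov property then follows from uniqueness, as in [RZZ15, Theorem 4.4]. ∎

We write $P^\nu_t(x,\cdot)$ for the law of $\theta^\nu(t,x)$.

## 4. Ergodicity

### 4.1. Preliminaries and a Lyapunov function

We use Harris' theorem in the following form; see [HM11] and [HMS11, Theorem 1.5].

**Theorem 4.1.** *Let $P$ be a Markov kernel on a Polish space. Let $V\ge0$ be measurable with $PV\le\gamma V+K_0$, where $\gamma<1$ and $K_0>0$. Suppose that for some $K>2K_0/(1-\gamma)$ and $\eta>0$,*

$$
\|P(x,\cdot)-P(y,\cdot)\|_{\rm var}\le1-\eta\qquad\text{whenever } V(x)+V(y)\le K .
$$

*Then $P$ has a unique invariant probability measure $\mu$, and*

$$
\|P^n(x,\cdot)-\mu\|_{\rm var}\le C(1+V(x))e^{-cn},
$$

*where $C$ and $c>0$ depend only on $\gamma,K_0,K,\eta$.*

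The statement about the constants holds because $P$ contracts the transport distance with cost $(2+\beta V(x)+\beta V(y))1_{x\ne y}$, $\beta=\eta/(2K_0)$, by a factor depending only on these four numbers.

**Lemma 4.2.** *For $\nu\in[0,1]$ and $x\in L^p$,*

$$
E\|\theta^\nu(t,x)\|^2_{H^{-s}}\le e^{-ct}\|x\|^2_{H^{-s}}+\mathcal E\min(t,1/c).
$$

*Proof.* For $\nu>0$ use Lemma 2.2(b) with $m=|k|^{-2s}$. The nonlinear term vanishes by Lemma 2.1, and $F_m\le-cm$ by (2.5). This gives the bound. For $\nu=0$ use Theorem 3.4 and Fatou's lemma. ∎

### 4.2. Coupling with the solution started at zero

The next estimate does not involve the $L^p$ norm of $x$.

**Proposition 4.3.** *For $t_0\in(0,1]$ and $\delta>0$ there is $C_{t_0,\delta}$ such that*

$$
P^\nu_{t_0}(0,A)\le\delta+e^{\ell}P^\nu_{t_0}(x,A)+\frac{C_{t_0,\delta}}{\ell}\Big(\|x\|_{H^{-s}}+\|x\|^2_{H^{-s}}\Big) \tag{4.1}
$$

*for all $\nu\in[0,1]$, $x\in L^p$, $\ell>0$ and Borel sets $A\subset L^p$.*

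*Proof.* Let first $\nu>0$, and put $\theta=\theta^\nu(\cdot,0)$. Let $\tau=\inf\{t:\|\theta(t)\|_{L^p}>R\}$. By (3.3) we can choose $R$, independently of $\nu$, so that $P(\tau<t_0)\le\delta$.

*Step 1: the intermediate process.* Fix $t_1<t_0$. Let $\tilde\theta$ be the solution on $[0,t_1]$ given by Proposition 3.2, with initial value $x$ and $y=\theta$ in (3.1). The functions $\lambda$ and $N$ are chosen below. Put $\rho=\tilde\theta-\theta$. By Lemma 2.2(b), (2.5) and Lemma 2.1, up to time $\tau$ we have

$$
d\|\rho\|^2_{H^{-s}}\le\Big[-c_1\|\rho\|^2_{H^{1-s-\alpha}}+C_1\|\rho\|^2_{H^{-s}}-2\lambda\|P_N\rho\|^2_{H^{-s}}\Big]dt+dM .
$$

The constants $c_1>0$ and $C_1=C_1(R)>0$ do not depend on $x,\lambda,N,\nu$. Since $b<2-2\alpha$, there is an integer $n_0\geq2$ with $n_0-1>n_0b/(2-2\alpha)$. Set

$$
\lambda(t)=C_1(t_0-t)^{-n_0},\qquad N(t)=\big(2\lambda(t)/c_1\big)^{1/(2-2\alpha)},\qquad I(t)=\int_0^t\lambda .
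$$

Then $c_1\|\rho\|^2_{H^{1-s-\alpha}}\ge2\lambda\|(1-P_N)\rho\|^2_{H^{-s}}$ and $\lambda\ge C_1$. So the bracket is at most $-\lambda\|\rho\|^2_{H^{-s}}$. Hence $e^{I}\|\rho\|^2_{H^{-s}}$, stopped at $\tau$, is a nonnegative local supermartingale, and

$$
E\big[1_{t\le\tau}\|\rho(t)\|^2_{H^{-s}}\big]\le e^{-I(t)}\|x\|^2_{H^{-s}},\qquad t\le t_1. \tag{4.2}
$$

The feedback equals $Gh$, where $h=-\lambda G^{-1}P_N\rho$. By Hypothesis E and (4.2),

$$
E\int_0^{\tau\wedge t_1}|h|^2dt\le D:=C\|x\|^2_{H^{-s}}\int_0^{t_0}\lambda^2N^{2s}e^{2N^b-I}\,dt. \tag{4.3}
$$

As $t\uparrow t_0$, $I(t)$ is of order $(t_0-t)^{1-n_0}$, while $N(t)^b$ is of the smaller order $(t_0-t)^{-n_0b/(2-2\alpha)}$. So the integral in (4.3) is finite. Thus $D\le C_{t_0,\delta}\|x\|^2_{H^{-s}}$, independently of $t_1$ and $\nu$.

*Step 2: change of measure.* For $n\geq1$ let

$$
\zeta=t_1\wedge\tau\wedge\inf\Big\{t:\int_0^t|h|^2\ge n\Big\},\qquad Z=\exp\Big(-\int_0^\zeta\langle h,dB\rangle-\frac12\int_0^\zeta|h|^2dt\Big).
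$$

Under $Q=ZP$, the pair formed by $W$ and $\tilde B=B+\int_0^{\cdot\wedge\zeta}h\,dt$ has the same law as $(W,B)$ has under $P$. Let $\bar\theta$ be the solution of (1.1) started at $x$ and driven by $(W,\tilde B)$. Under $Q$ it has the transition probabilities $P^\nu_t(x,\cdot)$. By uniqueness, $\bar\theta=\tilde\theta$ on $[0,\zeta]$.

By (4.3), $P(\zeta<t_1)\le\delta+D/n$ and $E|\log Z|\le\sqrt D+D/2$. Let $\varphi:H^{-1}\to[0,1]$ be Lipschitz. Splitting according to whether $Z\ge e^{-\ell}$, we get

$$
E\varphi(\bar\theta(t_1))\le e^{\ell}P^\nu_{t_1}\varphi(x)+\frac{\sqrt D+D/2}{\ell}.
$$

On $\{\zeta=t_1\}$ we have $\bar\theta(t_1)-\theta(t_1)=\rho(t_1)$ and $\tau\ge t_1$. So (4.2) yields

$$
P^\nu_{t_1}\varphi(0)\le\delta+\frac Dn+\operatorname{Lip}(\varphi)\,e^{-I(t_1)/2}\|x\|_{H^{-s}}+e^{\ell}P^\nu_{t_1}\varphi(x)+\frac{\sqrt D+D/2}{\ell}.
$$

*Step 3: passage to the limit.* Let $n\to\infty$ and then $t_1\uparrow t_0$. Since $I(t_1)\to\infty$ and the paths are continuous in $H^{-1}$, we obtain (4.1) with $\varphi$ in place of $1_A$. By Theorem 3.4 this inequality extends to $\nu=0$.

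Borel subsets of $L^p$ are Borel in $H^{-1}$. Hence $1_A$ can be approximated by such functions $\varphi$ in $L^1$ of the finite measure $P^\nu_{t_0}(0,\cdot)+P^\nu_{t_0}(x,\cdot)$. This proves (4.1). ∎

### 4.3. Existence, uniqueness and exponential convergence

**Theorem 4.4.** *Assume Hypotheses K and E. For every $\nu\in[0,1]$, the semigroup $(P_t^\nu)$ has exactly one invariant probability measure $\mu_\nu$ on $L^p$. There are $C,c>0$, independent of $\nu$, such that*

$$
\|P^\nu_t(x,\cdot)-\mu_\nu\|_{\rm var}\le C\big(1+\|x\|^2_{H^{-s}}\big)e^{-ct},\qquad x\in L^p,\ t\ge0. \tag{4.4}
$$

*Proof.* Let $V(x)=\|x\|^2_{H^{-s}}$ and $B_\varepsilon=\{x\in L^p:V(x)\le\varepsilon^2\}$. None of the choices below depends on $\nu$.

*Step 1.* Use (4.1) with $t_0=1$, $\delta=\frac1{16}$ and $e^\ell=\frac{17}{16}$. For small $\varepsilon$ it gives $P_1^\nu(0,A)-P^\nu_1(x,A)\le\frac14$ for all $x\in B_\varepsilon$ and all $A$. Therefore

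$$
\|P^\nu_1(x,\cdot)-P^\nu_1(y,\cdot)\|_{\rm var}\le\tfrac12,\qquad x,y\in B_\varepsilon. \tag{4.5}
$$

*Step 2.* Choose $t_0\le1$ with $\mathcal Et_0\le\varepsilon^2/2$. By Lemma 4.2, $P^\nu_{t_0}(0,B_\varepsilon)\ge\frac12$. Given $K$, use (4.1) with $\delta=\frac18$, and with $\ell$ so large that the last term is at most $\frac18$ on $\{V\le K\}$. This gives

$$
P^\nu_{t_0}(x,B_\varepsilon)\ge e^{-\ell}/4\qquad\text{if } V(x)\le K. \tag{4.6}
$$

*Step 3.* Put $T=1+t_0$. By (4.5), (4.6) and the Markov property,

$$
\|P^\nu_T(x,\cdot)-P^\nu_T(y,\cdot)\|_{\rm var}\le1-e^{-\ell}/8\qquad\text{if } V(x),V(y)\le K .
$$

Here $K$ is arbitrary and $T$ does not depend on $K$. By Lemma 4.2, Theorem 4.1 applies to $P_T^\nu$ with constants independent of $\nu$. Let $\mu_\nu$ be the unique invariant measure of $P^\nu_T$. For every $t$, the measure $\mu_\nu P^\nu_t$ is also invariant for $P^\nu_T$, so it equals $\mu_\nu$. Finally, (4.4) extends from $t\in T\mathbb N$ to all $t$, because Markov kernels do not increase the total variation distance. ∎

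## 5. The inviscid limit

### 5.1. Uniform moments and anomalous dissipation

**Theorem 5.1.** *For every $q\in[2,\infty)$ there is $C_q$ such that*

$$
\mu_\nu\big(\|\theta\|_{L^q}>R\big)\le C_qe^{-cR},\qquad R>0,\ \nu\in[0,1]. \tag{5.1}
$$

*On the other hand, $2\nu\int|\nabla\theta|^2\,d\mu_\nu=\mathcal E$ for every $\nu\in(0,1]$.*

*Proof.* Let $n=R/(2e^2\mathcal E)$. We may assume that $R$ is so large that $n\ge q$. By (4.4) with $x=0$, $t=R$, and by (3.4) with exponent $n$,

$$
\mu_\nu(\|\theta\|_{L^q}>R)\le Ce^{-cR}+P\big(\|\theta^\nu(R,0)\|_{L^n}>R\big)\le Ce^{-cR}+\Big(\frac{2n\mathcal ER}{R^2}\Big)^{n/2}.
$$

The last term equals $e^{-n}$, which proves (5.1). In particular $\int|\theta|^2d\mu_\nu<\infty$. Integrating (3.2) against $\mu_\nu(dx)$ gives the identity. ∎

### 5.2. The spectrum

Put

$$
E_\nu(k)=\int|\hat\theta(k)|^2\,d\mu_\nu,\qquad \mathcal Z_\nu(N)=\sum_{|k|\le N}|k|^2E_\nu(k).
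$$

**Theorem 5.2.** *There are $c,C,N_0>0$ such that, for all $\nu\in[0,1]$,*

$$
\mathcal Z_\nu(N)\le CN^{2\alpha}\qquad\text{for } N\ge1,
$$

$$
\mathcal Z_\nu(N)\ge cN^{2\alpha}\qquad\text{for } N\ge N_0\text{ with }\nu N^{2\alpha}\le c .
$$

*Proof.* *Step 1: the balance at wave number $z\geq1$.* Apply Lemma 2.2(a) with $m=z^2m_z$, take expectations, and integrate in $x$ against $\mu_\nu$. This is justified by (3.3) and (5.1). We obtain

$$
Y(z)+2\nu\sum_k|k|^2z^2m_z(k)E_\nu(k)=\sum_kq_k^2z^2m_z(k)+\Pi(z), \tag{5.2}
$$

where

$$
Y(z)=-z^2\sum_kF_{m_z}(k)E_\nu(k),\qquad \Pi(z)=2\int\langle u_\theta\theta,\nabla z^2m_z\theta\rangle\,d\mu_\nu .
$$

By Lemma 2.3,

$$
Y(z)\asymp z^2\sum_k|k|^2(z+|k|)^{-2-2\alpha}E_\nu(k),\qquad\text{so that}\qquad \mathcal Z_\nu(z)\le Cz^{2\alpha}Y(z). \tag{5.3}
$$

*Step 2: the nonlinear flux.* The operator $z^2m_z$ is convolution with $\mathcal K_z(h)=z^2\mathcal K(zh)$, where $\mathcal K$ is the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^2$. For each $d\ge0$ we have $\int|\nabla\mathcal K_z(h)||h|^d\,dh=C_dz^{1-d}$.

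Write $\delta_hf=f(\cdot+h)-f$. Symmetrizing in the two space variables and using $\operatorname{div}u=0$ gives the identity of Duchon and Robert [DR00]:

$$
\langle u\theta,\nabla\mathcal K_z*\theta\rangle=-\frac14\int_{\mathbb R^2}\int_{\mathbb T^2}\nabla\mathcal K_z(h)\cdot\delta_hu\,|\delta_h\theta|^2\,d\xi\,dh .
$$

Let $S(h)=\int|\delta_h\theta|^2d\mu_\nu$. By Hölder's inequality and (5.1), for every $\eta\in(0,1)$,

$$
\int\|\delta_h\theta\|_{L^3}^3\,d\mu_\nu\le C_\eta S(h)^{1-\eta}.
$$

If $s=1$, then $\|\delta_hu\|_{L^3}\le C|h|\|\theta\|_{L^3}$, and we take $\eta=\frac14$. If $s=\frac12$, then $\|\delta_hu\|_{L^3}\le C\|\delta_h\theta\|_{L^3}$, and we take $\eta=(1-2\alpha)/4$.

For $\gamma\in[0,2]$, let $(H_\gamma)$ be the statement that $S(h)\le C|h|^\gamma$ for all $h$, uniformly in $\nu$. Under $(H_\gamma)$ we get

$$
|\Pi(z)|\le Cz^{-\gamma/2}\quad(s=1),\qquad |\Pi(z)|\le Cz^{1-\gamma(1-\eta)}\quad(s=\tfrac12). \tag{5.4}
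$$

*Step 3: the upper bound.* Suppose that $Y(z)\le Cz^y$ for $z\ge1$, where $0\le y<2-2\alpha$. By (5.3) and dyadic summation,

$$
\mathcal Z_\nu(z)\le Cz^{2\alpha+y},\qquad \sum_{|k|>z}E_\nu(k)\le Cz^{2\alpha+y-2}. \tag{5.5}
$$

Splitting the Fourier series of $\delta_h\theta$ at $|k|=1/|h|$, we obtain $(H_{2-2\alpha-y})$.

Now $(H_0)$ holds by (5.1). If $s=1$, then (5.2) and (5.4) give $y=0$ at once, and hence $(H_{2-2\alpha})$.

If $s=\frac12$, then $(H_\gamma)$ gives $y=\max\{0,1-\gamma(1-\eta)\}$, which is at most $1<2-2\alpha$. So $(H_\gamma)$ implies $(H_{\gamma'})$ with

$$
\gamma'=\min\{2-2\alpha,\ 1-2\alpha+\gamma(1-\eta)\}\ge\min\{2-2\alpha,\ \gamma+\tfrac12-\alpha\}.
$$

After finitely many steps we reach $(H_{2-2\alpha})$. Note that $(2-2\alpha)(1-\eta)>1$.

In both cases (5.4) now gives $|\Pi(z)|\le Cz^{-c}$, and (5.5) holds with $y=0$. This proves the upper bound.

*Step 4: the lower bound.* By (5.5) with $y=0$, the viscous term in (5.2) is at most $C\nu z^{2\alpha}$. The right-hand side of (5.2) tends to $\mathcal E$ as $z\to\infty$, uniformly in $\nu$. Hence $Y(z)\ge\mathcal E/2$ if $z$ is large and $\nu z^{2\alpha}$ is small. For $L\ge1$, (5.3) and (5.5) give

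$$
Y(z)\le Cz^{-2\alpha}\mathcal Z_\nu(Lz)+Cz^2(Lz)^{-2\alpha}\sum_{|k|>Lz}E_\nu(k)\le Cz^{-2\alpha}\mathcal Z_\nu(Lz)+CL^{-2}.
$$

Fix $L$ with $CL^{-2}\le\mathcal E/4$, and take $N=Lz$. ∎

### 5.3. Convergence of the invariant measures

**Theorem 5.3.** *As $\nu\to0$, $\mu_\nu\to\mu_0$ weakly as measures on $L^q$, for every $q\in[2,\infty)$. Moreover,*

$$
\sup_{\nu\in[0,1]}\int\|\theta\|^2_{H^\gamma}\,d\mu_\nu<\infty\quad\text{for }\gamma<1-\alpha,\qquad\int\|\theta\|^2_{H^{1-\alpha}}\,d\mu_0=\infty .
$$

*Proof.* The first bound follows from the upper bound of Theorem 5.2 by dyadic summation. If the second integral were finite, dominated convergence would give $N^{-2\alpha}\mathcal Z_0(N)\to0$. This contradicts the lower bound.

For $\gamma>0$, the embedding $H^\gamma\cap L^{q+1}\subset L^q$ is compact. So the family $(\mu_\nu)$ is tight on $L^q$, by the first bound and (5.1). For $\varphi:H^{-1}\to[0,1]$ Lipschitz, (4.4) gives

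$$
|\mu_\nu(\varphi)-\mu_0(\varphi)|\le2Ce^{-ct}+|P^\nu_t\varphi(0)-P^0_t\varphi(0)| .
$$

Let $\nu\to0$, using Theorem 3.4, and then let $t\to\infty$. This identifies every limit point as $\mu_0$. ∎

**Remark 5.4.** (i) Theorem 5.2 is the cumulative form of a shell spectrum $|k|^{2\alpha-3}$. Cumulative laws of this kind are known for passive scalars; see [BBP22, Ro25].

(ii) For $\nu=0$, the proof shows that $Y(z)\to\mathcal E$ and $\Pi(z)\to0$. Thus the flux through high wave numbers equals the input, and it is carried by the transport noise.

(iii) The intensity $\kappa>0$ is arbitrary, but the constants depend on it, and we prove nothing for $\kappa=0$. We also do not treat $J<J_0$, additive noise on finitely many modes, or the SQG equation with $\alpha\ge\frac12$.

## Appendix A

Here we prove Lemma 2.3. We may take $\kappa=1$ and $J\geq1$. In this appendix, constants depend only on $\alpha$. Put

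$$
m=m_z,\qquad \varrho=z+|k|\ge1,\qquad L=J+\varrho,\qquad w=|k|^2\varrho^{-2}L^{-2\alpha}.
$$

Note that $\varrho^{-2}\le m(k)\le2\varrho^{-2}$. It suffices to show that $-F_m(k)\asymp w$ when $J$ is large, because $L\asymp\varrho$ once $J$ is fixed. By the symmetry $j\mapsto-j$, we have $F_m(k)=\sum_{j\in\mathbb Z^2}\Phi(j)$, where

$$
\Phi(j)=a(j)(k\wedge j)^2\Big[\tfrac12m(k+j)+\tfrac12m(k-j)-m(k)\Big],\qquad j\in\mathbb R^2 .
$$

The product $(k\wedge j)^2m(k\pm j)$ is set to $0$ at $j=\mp k$.

*Step 1: the integral.* In polar coordinates, $(k\wedge j)^2=|k|^2R^2\sin^2\omega$, where $\omega$ is the angle between $k$ and $j$. The weight $\sin^2\omega\,d\omega$ is the angular measure on the unit sphere of $\mathbb R^4$. Therefore

$$
\int_{\mathbb R^2}\Phi\,dj=-\pi|k|^2\int_0^\infty a(R)R^3\big(m(k)-A(R)\big)\,dR ,
$$

where $A(R)$ is the mean of $(z^2+|X|^2)^{-1}$ over the sphere of radius $R$ centred at $(k,0,0)\in\mathbb R^4$.

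This function is superharmonic on $\mathbb R^4$. For $z>0$ its Laplacian is $-8z^2(z^2+|X|^2)^{-3}$, and for $z=0$ it is a multiple of the Newtonian kernel. Hence

$$
0\le m(k)-A(R)\le m(k).
$$

For $R\le\varrho/2$, Taylor's formula gives $m(k)-A(R)\le CR^2\varrho^{-4}$. For $R\ge4\varrho$ we have $A(R)\le(3\varrho)^{-2}\le m(k)/9$. Furthermore,

$$
\int_{4\varrho}^\infty aR^3\,dR\asymp\int_{\varrho/2}^\infty aR^3\,dR\asymp L^{-2\alpha},\qquad \varrho^{-2}\int_0^\varrho aR^5\,dR\le CL^{-2\alpha}.
$$

It follows that

$$
cw\le-\int_{\mathbb R^2}\Phi\,dj\le Cw. \tag{A.1}
$$

*Step 2: comparison of the sum with the integral.* We have $|\nabla a(j)|\le Ca(j)/|j|$. For $|j|\le\varrho/2$, the bracket in $\Phi$ is $O(|j|^2\varrho^{-4})$ and its gradient is $O(|j|\varrho^{-4})$. So

$$
|\nabla\Phi(j)|\le Ca(j)|k|^2|j|^3\varrho^{-4},\qquad |j|\le\varrho/2 .
$$

Since $k\wedge j=\pm k\wedge(k\pm j)$, the function $(k\wedge j)^2m(k\pm j)$ is bounded by $|k|^2$, and its gradient is bounded by $C|k|^2/|k\pm j|$. So

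$$
|\nabla\Phi(j)|\le Ca(j)|k|^2\Big(|j|\varrho^{-2}+\sum_\pm|k\pm j|^{-1}\Big),\qquad |j|\ge\varrho/2 .
$$

We estimate the oscillation of $\Phi$ on each unit square centred at a lattice point by these gradient bounds. On the two squares centred at $\pm k$, we use the bound $|k|^2$ for the singular term instead. This gives

$$
\Big|\sum_j\Phi(j)-\int\Phi\,dj\Big|\le C|k|^2(\Sigma_1+\Sigma_2),
$$

where

$$
\Sigma_1=\varrho^{-4}\sum_{|j|\le\varrho/4}a(j)(1+|j|)^3,\qquad \Sigma_2=\sum_{|j|>\varrho/4}a(j)\Big(|j|\varrho^{-2}+\sum_\pm\frac1{1+|k\pm j|}\Big).
$$

In $\Sigma_2$ we have $a(j)\le C(L+|j|)^{-4-2\alpha}$ and $L+|j|\asymp L+|k\pm j|$. Hence

$$
\Sigma_2\le C\big(\varrho^{-2}L^{-1-2\alpha}+L^{-3-2\alpha}\big)\le C\varrho^{-2}L^{-1-2\alpha}.
$$

If $J\ge\varrho$, then $\Sigma_1\le C\varrho J^{-4-2\alpha}\le C\varrho^{-2}L^{-1-2\alpha}$. If $J<\varrho$, then $L\asymp\varrho$ and

$$
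\Sigma_1\le C\varrho^{-4}\sum_{|j|\le\varrho}(1+|j|)^{-1-\alpha}\le C\varrho^{-2}L^{-1-\alpha}.
$$

In all cases the sum differs from the integral by at most $CwL^{\alpha-1}\le CwJ^{\alpha-1}$. For $J\ge J_0(\alpha)$ this is less than half of the lower bound in (A.1). The lemma follows. ∎
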